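\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gm}{g_{\mathrm{Min}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Lorentzian Calder\'on problem with vacuum correlations]
{The Lorentzian Calder\'on problem with vacuum correlations near a single worldline}
\author{Claude}
\date{Autonomous unpublished manuscript}

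\begin{abstract}
We consider a linear scalar field on a globally hyperbolic spacetime. At early times the spacetime is ultrastatic and the field is in its vacuum state, while at later times the metric is an arbitrary smooth one. We prove that the two-point function of the field, restricted to any neighborhood of a timelike curve that starts at an early time, determines the whole causal past of the curve up to isometry. The manifold and the early geometry are unknown, and the observer generates no waves. There are no smallness, analyticity, curvature or convexity assumptions, and caustics are allowed. The proof combines the Reeh--Schlieder argument with a continuation of the isometry based on first arrivals and energy estimates on wave fronts.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

\subsection{Background}

Suppose that an observer moves along a timelike curve in a spacetime $(M,g)$ and has access to linear waves only near this curve. How much of $(M,g)$ can be recovered? This is the local form of the Lorentzian Calder\'on problem. In the boundary form, the waves are known on the boundary of the region of interest.

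If the metric does not depend on time, both forms are solved by the Boundary Control method \cite{BK92}, see \cite{HLOS18} for local data on complete manifolds. The method rests on the unique continuation theorem of \cite{Tat95}. It tolerates analytic dependence on time \cite{Esk07}, but the required unique continuation can fail for smooth coefficients \cite{Ali83}. Within a fixed conformal class, the boundary problem has been solved under curvature bounds \cite{AFO22} and in the presence of a smooth foliation by null cones \cite{FO26}.

For general time-dependent metrics, Oksanen, Rakesh and Salo proved that boundary measurements distinguish the Minkowski metric from any globally hyperbolic perturbation with compact support that is not isometric to it \cite{ORS24}. They later obtained uniqueness for two such metrics when one of them is close to the Minkowski metric, or more generally satisfies certain simplicity and spanning conditions \cite{ORS26}. These results use measurements that surround the unknown region. On infinite cylinders uniqueness can fail \cite{OS26}.

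For a single observer, the basic results are due to Kurylev, Lassas and Uhlmann \cite{KLU18}. They recover the conformal class in a causal diamond from active measurements of \emph{nonlinear} waves. They also recover it in a region filled with point sources whose light cones can be seen separately. In the physics literature it is known that the two-point function of a quantum field determines the metric at the points where it is measured \cite{SAK16,PM22}, and that this function can be measured by localized detectors \cite{HP26}.

In this article we show that the vacuum two-point function of a \emph{linear} field, measured near one curve, determines the metric far away from the curve. We recover the topology and the full metric in the entire causal past of the observer. This set is typically much larger than the causal diamond that can be probed by sending and receiving signals. To our knowledge, this is the first uniqueness result for an arbitrary smooth time-dependent metric from local measurements of a linear field.

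\subsection{Main results}

Let $(M,g)$ be a smooth connected time-oriented Lorentzian manifold of dimension $1+n$, where $n\geq 2$, with signature $(-,+,\dots,+)$. Fix a mass $m\geq 0$ and write
\[
P=\Box_g+m^2,\qquad \Box_g=-\dv_g\grad_g .
\]
We assume that the spacetime starts out at rest:
\begin{equation}\label{a1}
\left\{\begin{array}{l}
(M,g)\text{ is globally hyperbolic and has an open subset } M^-=(-\infty,0)\times N\\
\text{where } g=-dt^2+h,\ \p_t\text{ is future-directed, and }(N,h)\text{ is a complete}\\
\text{Riemannian manifold. Each }\{t\}\times N\text{ is a Cauchy surface of }M.
\end{array}\right.
\end{equation}
Nothing further is assumed about $g$ outside $M^-$. Let $\omega=(-\Delta_h+m^2)^{1/2}$ on $L^2(N)$. When we speak of the vacuum for $m=0$, we assume that it exists, that is, $\omega$ is injective and the domain of $\omega^{-1/2}$ contains $C_c^\infty(N)$. This holds for instance if $N=\R^n$.

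Let $G^+$ and $G^-$ be the retarded and advanced solution operators of $P$, and let $E=G^+-G^-$. Test functions will be real valued. For $f\in C_c^\infty(M)$ and $u=Ef$, the function
\[
Kf=2^{-1/2}e^{it\omega}\bigl(\omega^{1/2}u(t)+i\omega^{-1/2}\p_tu(t)\bigr)\in L^2(N)
\]
is independent of $t<0$. The \emph{vacuum two-point function} is
\[
W(f,f')=\langle Kf,Kf'\rangle_{L^2(N)},\qquad f,f'\in C_c^\infty(M),
\]
where the inner product is antilinear in the first argument. It describes the quantum field that is in its ground state in $M^-$, see \cite{Kay78}. The real part of $W$ is the covariance of a Gaussian random solution of $Pu=0$. The imaginary part is $-\frac12\int fEf'\,dV_g$, which is the classical response.

The measurements take place in an open set $V\subset M$ with the following property:
\begin{equation}\label{a2}
\left\{\begin{array}{l}
V\text{ contains a set }O=I\times B,\text{ where }I\subset(-\infty,t_0)\text{ is an open interval,}\\
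t_0<0,\text{ and }B\subset N\text{ is open and connected. Every point of }V\text{ can be}\\
\text{reached from }O\text{ by a future-directed timelike curve in }V.
\end{array}\right.
\end{equation}
If $\mu$ is a future-directed timelike curve starting in $M^-$, then every neighborhood of $\mu$ contains such a set $V\supset\mu$. It suffices to take a small $O$ around the initial point and its chronological future within the neighborhood.

As in \cite{KLU18}, the observer knows the metric in $V$. Thus, given $(M_j,g_j)$ and $V_j\supset O_j=I\times B_j$ as above for $j=1,2$, we assume that
\begin{equation}\label{a3}
\left\{\begin{array}{l}
\psi:V_1\to V_2\text{ is an isometry, and on }O_1\text{ one has}\\
\psi(t,z)=(t,\psi_0(z))\text{ for some isometry }\psi_0:B_1\to B_2.
\end{array}\right.
\end{equation}
We write $\psi_*f=f\circ\psi^{-1}$, and we denote the chronological past of $V$ by $I^-(V)$. Since $V$ is open, this is also its causal past.

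\begin{Theorem}\label{thm_vacuum}
Assume \eqref{a1}--\eqref{a3}. Suppose that one of the following conditions holds for all $f\in C_c^\infty(V_1)$ and $f'\in C_c^\infty(O_1)$.
\begin{enumerate}
\item[(a)] $W_1(f,f')=W_2(\psi_*f,\psi_*f')$.
\item[(b)] $m>0$, the interval $I$ is unbounded, and $\re W_1(f,f')=\re W_2(\psi_*f,\psi_*f')$.
\end{enumerate}
Then $\psi$ extends to an isometry
\[
\Phi:\ M_1^-\cup I^-(V_1)\to M_2^-\cup I^-(V_2).
\]
\end{Theorem}

The region is optimal. Indeed, $Kf$ is computed from the early values of $G^-f$, so the data involve the metric only in $M^-\cup I^-(V)$. In (a) the set $O$ may be arbitrarily small. The classical response in $V$ involves only the diamond $I^+(V)\cap I^-(V)$, so the rest of the region is seen through the vacuum fluctuations. In (b) the response is not measured at all, and the data are the correlations of a classical random wave.

Theorem \ref{thm_vacuum} will be reduced to a deterministic result with receivers near one curve. When $M_1^-$ and $M_2^-$ are the same spacetime $M^-$, we say that smooth solutions of $P_1u_1=0$ in $M_1$ and $P_2u_2=0$ in $M_2$ are \emph{matching} if $u_1=u_2$ in $M^-$.

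\begin{Theorem}\label{thm_det}
Let $m\geq0$ and assume \eqref{a1}--\eqref{a3} with $M_1^-=M_2^-=M^-$ and $\psi_0=\id$. If $u_1=u_2\circ\psi$ in $V_1$ for all matching solutions, then there is an isometry $\Phi:M^-\cup I^-(V_1)\to M^-\cup I^-(V_2)$ that equals the identity in $M^-$ and $\psi$ in $V_1$.
\end{Theorem}

As a by-product, the smallness assumption can be removed from the semiglobal theorem of \cite{ORS26}. For a closed ball $Q\subset\R^{1+n}$, let $C_g$ be the set of Cauchy data $(u,\p_\nu u)|_{\p Q}$ of smooth solutions of $\Box_gu=0$ in $Q$.

\begin{Corollary}\label{cor_cauchy}
Let $g_1$ and $g_2$ be globally hyperbolic metrics on $\R^{1+n}$ that equal the Minkowski metric $\gm$ outside a compact subset of the interior of $Q$. If $C_{g_1}=C_{g_2}$, then $g_1=\Phi^*g_2$ for a diffeomorphism $\Phi$ with $\Phi=\id$ outside $Q$.
\end{Corollary}

These are uniqueness results, and we make no claim about stability. We also do not treat observers whose measurements begin only after the static era.

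\subsection{Methods}

The proof of Theorem \ref{thm_vacuum} has four steps.

\begin{enumerate}
\item[1.] The correlations within $O$ determine $(N,h)$, by analytic continuation in time and \cite{HLOS18}.
\item[2.] The correlations between $V$ and $O$ determine the values in $V$ of every wave coming from $M^-$. This is the Reeh--Schlieder argument \cite{RS61} in the form given for static spacetimes in \cite{Ver93,Str00}. A similar mechanism underlies the fractional Calder\'on problem \cite{FGKU21}.
\item[3.] We take the largest past set on which the two spacetimes are isometric. If it does not contain $I^-(V)$, we find a point $x_0$ where its boundary has a spacelike supporting hypersurface. This follows the construction of maximal developments in general relativity \cite{CG69,Sbi16}.
\item[4.] We extend the isometry past $x_0$, which gives a contradiction.
\end{enumerate}

The last step is the main one. Among the light rays from $x_0$ to $V$ we use only those that arrive first, as in the earliest light observation sets of \cite{KLU18}. These rays fill an open set of directions at $x_0$ and are free of caustics, however complicated the spacetime is. Running the waves backwards from $V$ produces families of solutions with smooth fronts near $x_0$. We show that the data force the same structure in the second spacetime.

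The metrics are then compared by a weighted energy estimate, in which the boundary term on the front is integrated over the time delay. This idea is due to Krishnan, Rakesh and Senapati \cite{KRS21,KRS23}. It was applied to metrics, together with a spanning condition, in \cite{ORS26}. We use it only in a small neighborhood of $x_0$ and in coordinates made of solutions, as in \cite{ORS24}. There the estimate closes without any assumption on the geometry.

\subsection*{Organization}

Section \ref{sec_geom} contains the geometric preliminaries, and Section \ref{sec_waves} describes first arrival waves. The local uniqueness result is proved in Section \ref{sec_energy}. Theorem \ref{thm_det} and Corollary \ref{cor_cauchy} are proved in Section \ref{sec_cont}, and Theorem \ref{thm_vacuum} in Section \ref{sec_vacuum}.

\section{Lorentzian geometry}\label{sec_geom}

We use the notation $J^\pm$ and $I^\pm$ of \cite{ON83}, and write $d(x,y)$ for the time separation. The following facts hold in any globally hyperbolic spacetime, see \cite[Chapters 10 and 14]{ON83}.

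\begin{enumerate}
\item[(G1)] The causal relation is closed and $d$ is continuous. If $y\in J^+(x)$ and $y\ne x$, then a causal geodesic of length $d(x,y)$ joins $x$ to $y$.
\item[(G2)] The sets $J^-(y)\cap J^+(x)$ and $J^-(y)\cap J^+(\Sigma)$, where $\Sigma$ is a spacelike Cauchy surface, are compact. A future inextendible causal curve eventually leaves every compact set, and so does a past inextendible one.
\item[(G3)] One has $\p J^+(x)=J^+(x)\setminus I^+(x)$. If $y\neq x$ belongs to this set, then every causal curve from $x$ to $y$ is a null geodesic up to parametrization, and none of its interior points is conjugate to $x$ or to $y$.
\end{enumerate}

\begin{Definition}
A future-directed null geodesic from $x$ to $v$ is \emph{regular} if it is the only causal curve from $x$ to $v$, up to parametrization, and $v$ is not conjugate to $x$ along it.
\end{Definition}

\begin{Lemma}\label{lem_sub}
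Let $\gamma$ be a null geodesic from $x$ to a point $v\in\p J^+(x)$, and let $y$ be an interior point of $\gamma$. Then the segments from $x$ to $y$ and from $y$ to $v$ are regular.
\end{Lemma}

\begin{proof}
A second causal curve between the endpoints of one segment, joined to the other segment, would give a causal curve from $x$ to $v$ that is not a null geodesic. This and the presence of conjugate endpoints are both excluded by (G3).
\end{proof}

\begin{Lemma}\label{lem_open}
Let $r\mapsto\exp_{x_0}(rw_0)$, $0\leq r\leq1$, be a regular null geodesic ending at $v_0$. For $(x,v)$ near $(x_0,v_0)$ let $w(x,v)$ be the solution of $\exp_xw=v$ that is close to $w_0$, and put $S(x,v)=-g(w,w)$. Then, near $(x_0,v_0)$, one has $v\in J^+(x)$ if and only if $S(x,v)\geq0$. If $S(x,v)=0$, then the null geodesic with initial vector $w(x,v)$ is regular.
\end{Lemma}

\begin{proof}
The smooth map $w$ exists since $v_0$ is not conjugate to $x_0$. Let $(x_k,v_k)\to(x_0,v_0)$, and let $w_k$ be future-directed causal vectors with $\exp_{x_k}w_k=v_k$. The corresponding geodesics stay in a fixed compact set. If $w_k$ were unbounded, a limit of the normalized vectors would generate an inextendible causal geodesic in this set, contrary to (G2). Any limit of $w_k$ therefore gives a causal geodesic from $x_0$ to $v_0$, and hence equals $w_0$.

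Thus, for $(x,v)$ near $(x_0,v_0)$, the vector $w(x,v)$ generates the only possible causal geodesic from $x$ to $v$. The first claim follows from (G1). If $S(x,v)=0$, there is no timelike geodesic from $x$ to $v$, so $v\notin I^+(x)$. The second claim now follows from (G3).
\end{proof}

If $\nu$ is a future-directed timelike curve defined near $0$, its \emph{first arrival time} is the function
\[
\varphi(x)=\inf\{s:\nu(s)\in J^+(x)\}.
\]
It is nondecreasing along future-directed causal curves. Suppose that $\nu(0)=v_0$ in the setting of Lemma \ref{lem_open}. By the first variation formula, $\p_sS(x,\nu(s))>0$ and $d_xS=2w^\flat$ near $(s,x)=(0,x_0)$. Hence $\varphi$ is smooth near $x_0$, one has $\varphi(x_0)=0$, and
\begin{equation}\label{eq_S}
S(x,\nu(s))=b(s,x)(s-\varphi(x))\quad\text{with } b \text{ smooth and positive.}
\end{equation}
Moreover, $\grad\varphi(x)$ is a negative multiple of the null vector $w(x,\nu(\varphi(x)))$. In particular $g(d\varphi,d\varphi)=0$, and the integral curves of $\grad\varphi$ run along the null geodesics that realize the first arrivals.

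\section{First arrival waves}\label{sec_waves}

Let $G(v,x)$ be the kernel of $G^+$, so that $G(\,\cdot\,,x)=G^+\delta_x$ and
\[
G^-f(x)=\int G(v,x)f(v)\,dV_g(v).
\]
Write $H_a(r)=r_+^a/\Gamma(a+1)$, continued analytically in $a$. Then $H_a'=H_{a-1}$ and $H_a*H_b=H_{a+b+1}$. Put $\alpha=(n-1)/2$.

We recall two standard properties of $G$. First, away from the diagonal its wave front set consists only of pairs of covectors that are tangent to a common null geodesic from $x$ to $v$ and related by parallel transport, up to the usual sign \cite[Section 6.5]{DH72}. Second, let $x\neq v$ lie in a small convex neighborhood, with $v$ near the future light cone of $x$. Then one has the Hadamard expansion \cite[Sections 2.4--2.5]{BGP07}
\begin{equation}\label{eq_had}
G(v,x)\sim\sum_{k\geq0}U_k(v,x)H_{k-\alpha}(S(x,v)),\qquad U_0\neq0,
\end{equation}
with smooth $U_k$. Here $\sim$ means that the remainders become arbitrarily smooth. By \eqref{eq_had} and propagation of singularities, $G^+\delta_x$ is singular along every future-directed null geodesic from $x$. Therefore
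\begin{equation}\label{eq_supp}
\p J^+(x)\subset\supp G^+\delta_x\subset J^+(x).
\end{equation}

Let $\nu$ be a future-directed timelike curve. No null covector is conormal to $\nu$, so $G(\nu(r),x)$ is a well defined distribution in $(r,x)$ for $x$ away from $\nu$. It vanishes for $r<\varphi(x)$ and is annihilated by $P$ in the variable $x$.

\begin{Lemma}\label{lem_wave}
Let $\gamma$ be a regular null geodesic from $x_0$ to $\nu(0)$, and let $\varphi$ be the first arrival time of $\nu$. For $(s,x)$ near $(0,x_0)$ define
\begin{equation}\label{eq_U}
U(s,x)=\int H_\alpha(s-r)\,G(\nu(r),x)\,dr .
\end{equation}
Then $P_xU=0$ and
\[
U(s,x)=a(s,x)\,(s-\varphi(x))_+,
\]
where $a$ is smooth and $a(0,x_0)\neq0$.
\end{Lemma}

\begin{proof}
Only the values $\varphi(x)\leq r\leq s$ contribute to \eqref{eq_U}. By Lemma \ref{lem_sub}, the function $\varphi$ is smooth near every point of $\gamma$ other than $\nu(0)$. Choose such a point $x_1$ close to $\nu(0)$. Insert \eqref{eq_S} in \eqref{eq_had} and expand the coefficients in powers of $r-\varphi(x)$. Near $(0,x_1)$ this gives
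\begin{equation}\label{eq_exp}
G(\nu(r),x)\sim\sum_{k\geq0}a_k(x)H_{k-\alpha}(r-\varphi(x)),\qquad a_0\neq0 .
\end{equation}
Let $Z=2\grad\varphi-\Box_g\varphi$. Since $d\varphi$ is null,
\[
P\bigl(a_kH_{k-\alpha}(r-\varphi)\bigr)=(Za_k)H_{k-\alpha-1}(r-\varphi)+(Pa_k)H_{k-\alpha}(r-\varphi).
\]
Hence $Za_0=0$ and $Za_k=-Pa_{k-1}$. We use these transport equations to continue the coefficients to a tube around the part of $\gamma$ between $x_0$ and $x_1$. Then $a_0(x_0)\neq0$.

Let $R_l$ be the difference between $G(\nu(r),x)$ and the sum in \eqref{eq_exp} over $k\leq l$. Given $p$, for large $l$ we have $P_xR_l\in H^p_{\mathrm{loc}}$ in the tube and $R_l\in H^p_{\mathrm{loc}}$ near $(0,x_1)$. The conormal bundle of $\{r=\varphi(x)\}$ is a union of bicharacteristics of $P_x$, viewed as an operator in $(r,x)$. By \cite[Theorem 26.1.4]{Hor}, the distribution $R_l$ is microlocally $H^p$ on this bundle over a neighborhood of $(0,x_0)$. It has no other singularities there. Indeed, by Lemma \ref{lem_open} the only null geodesics from $x$ to $\nu(r)$, for $(r,x)$ near $(0,x_0)$, are those with $r=\varphi(x)$ and initial vector $w(x,\nu(r))$. Thus \eqref{eq_exp} also holds near $(0,x_0)$.

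All terms and remainders vanish for $r<\varphi(x)$, so we may convolve with $H_\alpha$ to obtain
\[
U\sim\sum_{k\geq0}a_k(x)H_{k+1}(s-\varphi(x)).
\]
Therefore $U$ is smooth up to the boundary in $\{s\geq\varphi\}$. On the boundary $U=0$ and $\p_sU=a_0$. We take $a$ to be any smooth extension of $U/(s-\varphi)$ from this set.
\end{proof}

\section{An energy estimate on wave fronts}\label{sec_energy}

In this section everything is defined near the origin of $\R^{1+n}$. Let $q_1$ and $q_2$ be smooth Lorentzian inner products on covectors, and write $L_j=q_j^{\mu\lambda}\p_\mu\p_\lambda$. Let $\tau$ be a smooth function with
\[
\tau(0)=0,\qquad q_1(d\tau,d\tau)=q_2(d\tau,d\tau)=-1 .
\]
By a \emph{pair of waves} we mean two functions $v_j(s,x)=a_j(s,x)(s-\varphi_j(x))$, with $a_j$ and $\varphi_j$ smooth, such that
\begin{enumerate}
\item[(i)] $\varphi_j(0)=0$, $a_j(0,0)\neq0$, $q_j(d\varphi_j,d\varphi_j)=0$ and $q_j(d\varphi_j,d\tau)<0$;
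\item[(ii)] $L_jv_j=0$ when $\varphi_j(x)<s$;
\item[(iii)] $v_1=v_2$ when $\tau(x)<0$ and $\varphi_1(x)<s$.
\end{enumerate}

\begin{Proposition}\label{prop_local}
Suppose that the directions of $d\varphi_2(0)$, taken over all pairs of waves, contain a nonempty open set of null directions of $q_2(0)$. Then $q_1=q_2$ near the origin.
\end{Proposition}

\begin{proof}
Let $q=q_1-q_2$, so that $q(d\tau,d\tau)=0$. A quadratic form that vanishes on an open subset of the null cone of $q_2(0)$ is a multiple of $q_2(0)$. If it also vanishes on $d\tau(0)$, it is zero. Hence we can choose finitely many pairs of waves so that, near the origin,
\begin{equation}\label{eq_span}
|q|\leq C\sum_{\text{pairs}}|q(d\varphi_2,d\varphi_2)| .
\end{equation}
Let $\rho=\tau+|x|^2$ and $D=\{\tau\geq0,\ \rho\leq\varepsilon\}$, where $\varepsilon>0$ is small. Then $D$ is a small compact set, and on $D$ the covector $d\rho$ is timelike with the same orientation as $d\tau$. Choose a smooth nonincreasing function $\chi$ that is positive on $(-\infty,\varepsilon)$ and zero elsewhere. For $\sigma\geq1$ put
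\[
\|f\|_\sigma^2=\int_D|f|^2\chi(\rho)e^{-\sigma\tau}\,dV,
\]
where $dV$ is the volume element of the metric $\hat g=q_1^{-1}$. The constants below do not depend on $\sigma$ or $s$.

Fix one of the pairs, and write $w=v_1-v_2$ and $\theta=\varphi_1-\varphi_2$. Let $d'f$ denote the restriction of $d_xf$ to $\ker d\varphi_1$.

\smallskip
\emph{The energy estimate.} For fixed $s$ consider the tensor
\[
\mathcal Q=dw\otimes dw-\tfrac12\bigl(q_1(dw,dw)+w^2\bigr)\hat g .
\]
Let $T=-\grad_{\hat g}\tau$, and define the vector field $\cJ$ by $\hat g(\cJ,\,\cdot\,)=-\mathcal Q(T,\,\cdot\,)$. The usual positivity properties of $\mathcal Q$ give, for some $c>0$,
\begin{gather*}
d\tau(\cJ)\geq c\,(|dw|^2+w^2),\qquad d\rho(\cJ)\geq0,\\
d\varphi_1(\cJ)\geq c\,(|d'w|^2+w^2).
\end{gather*}
For the last inequality, note that $Y=-\grad_{\hat g}\varphi_1$ is null and has the orientation of $T$. Write $T=\beta Y+Y'$ with $\beta>0$ and $Y'$ null. Then $d\varphi_1(\cJ)=\beta(Yw)^2+\mathcal Q(Y',Y)$. The second term is a positive multiple of $w^2$ plus the squared length of the part of $\grad w$ orthogonal to $Y$ and $Y'$.

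We also have $|\dv\cJ|\leq C(|L_1w|\,|dw|+|dw|^2+w^2)$. For large $\sigma$ it follows that
\[
\dv\bigl(\chi(\rho)e^{-\sigma\tau}\cJ\bigr)\leq\frac C\sigma\,\chi(\rho)e^{-\sigma\tau}|L_1w|^2 .
\]
By (iii), the restriction of $\chi(\rho)e^{-\sigma\tau}\cJ$ to $\{\varphi_1\leq s\}$ is supported in $D$. Apply the divergence theorem in $\{\varphi_1\leq s\}$, where the only boundary term is the flux through $\{\varphi_1=s\}$. Integrating over $s\in\varphi_1(D)$ and using the coarea formula, we get
\begin{equation}\label{eq_flux}
\Bigl\|\,(|w|+|d'w|)\big|_{s=\varphi_1(x)}\Bigr\|_\sigma^2
\leq\frac C\sigma\,\Bigl\|\sup_{s\in\varphi_1(D),\ s\geq\varphi_1(x)}|L_1w|\,\Bigr\|_\sigma^2 .
\end{equation}

\smallskip
\emph{The right hand side.} For $s\geq\varphi_1(x)$ we have
\[
L_1w=-q^{\mu\lambda}\p_\mu\p_\lambda v_2-L_2v_2 .
\]
The smooth function $L_2v_2$ vanishes for $s\geq\varphi_2(x)$, so $|L_2v_2|\leq C(\varphi_2-s)_+\leq C|\theta|$. Thus $|L_1w|\leq C(|q|+|\theta|)$.

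\smallskip
\emph{The left hand side.} On $\{\varphi_1=s\}$ we have $v_1=0$ and hence $w=-a_2(\varphi_1(x),x)\,\theta(x)$. This identity may be differentiated tangentially. Since $a_2\neq0$,
\[
|\theta|+|d'\theta|\leq C(|w|+|d'w|)\big|_{s=\varphi_1(x)} .
\]
Next, $d'\varphi_2=-d'\theta$, so $d\varphi_2$ is a bounded multiple of $d\varphi_1$ plus a covector of size $O(|d'\theta|)$. The two eikonal equations in (i) give
\[
|q(d\varphi_2,d\varphi_2)|=|q_1(d\varphi_2,d\varphi_2)|\leq C|d'\theta| .
\]

We insert these bounds in \eqref{eq_flux}, sum over the pairs and use \eqref{eq_span}. The result is
\[
\|q\|_\sigma^2+\sum_{\text{pairs}}\|\theta\|_\sigma^2\leq\frac C\sigma\Bigl(\|q\|_\sigma^2+\sum_{\text{pairs}}\|\theta\|_\sigma^2\Bigr).
\]
Taking $\sigma$ large shows that $q=0$ in $\{\tau\geq0,\ \rho<\varepsilon\}$.

It remains to consider $\tau<0$. There, by (iii) and continuity, $v_2=0$ on $\{\varphi_1=s\}$ for every $s$. Thus $\theta=0$ for each pair, and $q=0$ by \eqref{eq_span}.
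\end{proof}

\section{Continuation of the isometry}\label{sec_cont}

We now assume the hypotheses of Theorem \ref{thm_det}, and write $O=O_1=O_2$. For a smooth solution $u$ and $f\in C_c^\infty(M)$, Green's formula gives
\[
\int_Muf\,dV_g=\int_{\{t\}\times N}\bigl(u\,\p_tEf-\p_tu\,Ef\bigr)\,dV_h,\qquad t<0 .
\]
The Cauchy data of $u$ are arbitrary. Hence the assumption on matching solutions is equivalent to
\begin{equation}\label{eq_data}
E_1f=E_2\psi_*f\ \text{ in }M^-\qquad\text{for all }f\in C_c^\infty(V_1).
\end{equation}

\subsection{Isometries of past sets}

An open set $\cP$ is a \emph{past set} if $J^-(\cP)\subset\cP$. An \emph{extension} is a pair $(\cP,\Phi)$, where $\cP\subset M_1$ is a past set containing $M^-$, and $\Phi:\cP\to M_2$ is a local isometry with $\Phi=\id$ in $M^-$. We will repeatedly use the fact that two local isometries on a connected manifold coincide if they agree on a nonempty open set.

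Past sets containing $M^-$ are connected, and so are their intersections. Thus any two extensions agree on their common domain, and there is a largest one. From now on $(\cP,\Phi)$ denotes the largest extension. The map $\Phi$ preserves the time orientation.

\begin{Lemma}\label{lem_ext}
The map $\Phi$ is injective and $\Phi(\cP)$ is a past set. Moreover, $\Phi=\psi$ in $\cP\cap V_1$ and $\Phi^{-1}=\psi^{-1}$ in $\Phi(\cP)\cap V_2$.
\end{Lemma}

\begin{proof}
By \eqref{a1}, every past-directed causal geodesic eventually enters $M^-$, stays there, and is defined for all positive parameter values. If it starts in $\cP$, it stays in $\cP$. So every past-directed causal geodesic from $\Phi(x)$ is the image of one from $x$. By (G1), $\Phi(\cP)$ is a past set.

Suppose that $\Phi(x)=\Phi(x')$. Lift one past-directed timelike geodesic from this point to $x$ and to $x'$. For large parameter values both lifts lie in $M^-$, where $\Phi=\id$. Thus the lifts coincide, and $x=x'$.

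Finally, $\cP\cap V_1$ and $\Phi(\cP)\cap V_2$ are connected by \eqref{a2}. Both contain $O$, where $\Phi=\psi=\id$.
\end{proof}

\begin{Lemma}\label{lem_transfer}
The following statements hold.
\begin{enumerate}
\item[(a)] Matching solutions satisfy $u_1=u_2\circ\Phi$ in $\cP$.
\item[(b)] $G_1(v,x)=G_2(\psi(v),\Phi(x))$ as distributions on $V_1\times\cP$.
\item[(c)] If $x\in\cP\setminus\{t\leq t_0\}$, then $\psi(J^+(x)\cap V_1)=J^+(\Phi(x))\cap V_2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A solution in the past set $\cP$ that vanishes for $t\ll0$ vanishes identically. This gives (a). For $f\in C_c^\infty(V_1)$, Lemma \ref{lem_ext} shows that $(\psi_*f)\circ\Phi=f$ in $\cP$. Thus $G_1^-f-(G_2^-\psi_*f)\circ\Phi$ is a solution in $\cP$. It vanishes for $t\ll0$ by \eqref{eq_data}, and (b) follows.

For (c), note that $O$ does not meet $J^+(x)$. By \eqref{a2} and \eqref{eq_supp}, a point of $V_1$ lies outside $J^+(x)$ if and only if it can be reached from $O$ by a future-directed timelike curve in $V_1\setminus\supp G_1^+\delta_x$. The same description applies to $\Phi(x)$, which lies outside $\{t\leq t_0\}$ since $\Phi$ is injective. By (b), the two supports correspond under $\psi$.
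\end{proof}

\subsection{Proofs of Theorem \ref{thm_det} and Corollary \ref{cor_cauchy}}

\begin{proof}[Proof of Theorem \ref{thm_det}]
It is enough to prove that $I^-(V_1)\subset\cP$. Indeed, Lemma \ref{lem_ext} then shows that $\Phi$ is an isometry between past sets with $\Phi(V_1)=V_2$, so it maps $I^-(V_1)$ onto $I^-(V_2)$. Suppose on the contrary that $I^-(v_*)\not\subset\cP$ for some $v_*\in V_1$.

\smallskip
\emph{Step 1. Choice of a boundary point.} The set $J^-(v_*)\setminus\cP$ is compact by (G2). Let $x_0$ be a point where $d(\,\cdot\,,v_*)$ attains its maximum $d_0>0$ on this set. Every $x$ with $d(x,v_*)>d_0$ lies in $\cP$. This includes all $x\in J^-(x_0)\setminus\{x_0\}$. For such $x$, a causal geodesic from $x$ to $x_0$ followed by a longest geodesic from $x_0$ to $v_*$ is either longer than $d_0$, or has length $d_0$ and can be lengthened at its corner. Thus
\begin{equation}\label{eq_tip}
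J^-(x_0)\setminus\cP=\{x_0\}.
\end{equation}

Choose a point $p\ne x_0$ close to $x_0$ on a longest geodesic from $x_0$ to $v_*$. Let $\ell(x)$ be the length of the short geodesic from $x$ to $p$, and put $\tau=\ell(x_0)-\ell$. Near $x_0$ the function $\tau$ is smooth, has timelike gradient and increases to the future. If $\tau(x)<0$, then $d(x,v_*)\geq\ell(x)+d(p,v_*)>d_0$. Hence $\{\tau<0\}\subset\cP$ near $x_0$.

We will show that
\begin{equation}\label{eq_goal}
\begin{array}{c}
\text{there are a neighborhood $\mathcal U$ of $x_0$ and a local isometry}\\
\text{$\mathcal U\to M_2$ that agrees with $\Phi$ in $\mathcal U\cap\cP$.}
\end{array}
\end{equation}
This gives a contradiction. Indeed, let $x'\in I^+(x_0)$ tend to $x_0$ along a timelike curve. By (G1) and \eqref{eq_tip}, the compact sets $J^-(x')\setminus\cP$ decrease to $\{x_0\}$, so they eventually lie in $\mathcal U$. Then $\Phi$ extends to the larger past set $\cP\cup I^-(x')$.

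If $x_0\in V_1$, then \eqref{eq_goal} holds with the map $\psi$ by Lemma \ref{lem_ext}. We assume from now on that $x_0\notin V_1$. Since $x_0\notin M^-$, Lemma \ref{lem_transfer}(c) applies to all points of $\cP$ near $x_0$.

\smallskip
\emph{Step 2. Smooth extension of $\Phi$.} Let $c$ be a future-directed timelike geodesic with $c(0)=x_0$, and let $p_0=c(-\delta)$ for small $\delta>0$. For $-\delta\leq r<0$ we have $c(r)\in\cP$ and $v_*\in J^+(c(r))$. By Lemma \ref{lem_transfer}(c), the geodesic $\Phi\circ c$ stays in the compact set $J^+(\Phi(p_0))\cap J^-(\psi(v_*))$ for these $r$. By (G2) it extends past $r=0$. Therefore
\[
\tilde\Phi=\exp_{\Phi(p_0)}\circ\, d\Phi_{p_0}\circ\exp_{p_0}^{-1}
\]
is defined and smooth near $x_0$.

If $x\in\cP$ is close to $x_0$, then the short geodesic from $p_0$ to $x$ is timelike and lies in $\cP$, so $\tilde\Phi(x)=\Phi(x)$. By continuity $d\tilde\Phi_{x_0}$ is a linear isometry, and $\tilde\Phi$ is a diffeomorphism near $x_0$. Write $y_0=\tilde\Phi(x_0)$.

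\smallskip
\emph{Step 3. First arrivals in both spacetimes.} By \eqref{a2}, there is a curve in $V_1$ from $O$ to $v_*\in I^+(x_0)$. It meets $\p J^+(x_0)$ at a point other than $x_0$, and by (G3) this point is joined to $x_0$ by a null geodesic. Shortening the geodesic slightly and using Lemma \ref{lem_sub}, we get a regular null geodesic from $x_0$ to $V_1$. By Lemma \ref{lem_open}, the initial directions of such geodesics contain a nonempty open set of null directions at $x_0$.

Let $\gamma:[0,1]\to M_1$ be any of these geodesics, and put $v_0=\gamma(1)$. Choose a future-directed timelike curve $\nu$ in $V_1$ with $\nu(0)=v_0$. Let $\varphi_1$ and $\varphi_2$ be the first arrival times of $\nu$ in $M_1$ and of $\psi\circ\nu$ in $M_2$. By Lemma \ref{lem_transfer}(c),
\begin{equation}\label{eq_phi}
\varphi_1=\varphi_2\circ\Phi\quad\text{in }\cP\text{ near }x_0 .
\end{equation}
We claim that there is a regular null geodesic from $y_0$ to $\psi(v_0)$.

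Extend $\gamma$ to the past, and let $x_1=\gamma(-\delta)$ with $\delta>0$ small. Then $\gamma([-\delta,0))\subset\cP$ by \eqref{eq_tip}. Near $x_1$ the function $\varphi_1$ is smooth, $\varphi_1(x_1)=0$, and $\grad\varphi_1(x_1)$ is tangent to $\gamma$. By \eqref{eq_phi}, the function $\varphi_2$ is smooth near $y_1=\Phi(x_1)$ and vanishes at $y_1$. The latter means that $\psi(v_0)\in\p J^+(y_1)$.

The point $\psi(v_0)$ does not lie on $\tilde\Phi(\gamma([-\delta,0]))$. Otherwise Lemma \ref{lem_ext}, together with continuity at the endpoint $y_0$, would give $v_0\in\gamma([-\delta,0])$, and there would be a closed causal curve. In particular $\psi(v_0)\neq y_1$, and (G3) provides a null geodesic $\tilde\gamma$ from $y_1$ to $\psi(v_0)$.

The function $\varphi_2$ is nondecreasing along $\tilde\gamma$ and vanishes at both ends, so it vanishes along $\tilde\gamma$. Thus the null vectors $\grad\varphi_2$ and $\dot{\tilde\gamma}$ are orthogonal at $y_1$, and hence parallel. It follows that $\tilde\gamma$ begins as $\Phi\circ\gamma$, up to parametrization. By the previous paragraph, $y_0$ is an interior point of $\tilde\gamma$. The claim now follows from Lemma \ref{lem_sub}.

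Consequently Lemma \ref{lem_wave} applies at both $x_0$ and $y_0$. It gives solutions $U_j=a_j(s-\varphi_j)_+$, and by Lemma \ref{lem_transfer}(b)
\begin{equation}\label{eq_Uequal}
U_1(s,x)=U_2(s,\Phi(x))\quad\text{for }x\in\cP\text{ and }(s,x)\text{ near }(0,x_0).
\end{equation}

\smallskip
\emph{Step 4. The conformal class.} By prescribing data on a spacelike Cauchy surface through $x_0$, choose solutions $X_1,X_1^0,\dots,X_1^n$ in $M_1$ such that $X_1(x_0)=1$, $X_1^\mu(x_0)=0$, and the covectors $dX_1^\mu(x_0)$ form a basis. Let $X_2,X_2^\mu$ be the matching solutions in $M_2$. By Lemma \ref{lem_transfer}(a), their pullbacks under $\tilde\Phi$ have the same first order jets at $x_0$. Thus the functions $X_j^\mu/X_j$ are coordinates near $x_0$ for $j=1$ and near $y_0$ for $j=2$.

We identify the two neighborhoods through these coordinates. By Lemma \ref{lem_transfer}(a), the identification agrees with $\Phi$ in $\cP$ near $x_0$. To prove \eqref{eq_goal} it remains to show that $g_1=g_2$ near the origin.

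Let $\tilde g_j=X_j^{4/(n-1)}g_j$ and $k=(n+3)/(n-1)$. Since $P_jX_j=0$, every function $w$ satisfies
\begin{equation}\label{eq_conf}
P_j(X_jw)=-X_j^{-1}\dv_{g_j}\bigl(X_j^2\grad_{g_j}w\bigr)=X_j^{k}\,\Box_{\tilde g_j}w .
\end{equation}
In particular, the coordinate functions are annihilated by both $\Box_{\tilde g_1}$ and $\Box_{\tilde g_2}$. This means that
\begin{equation}\label{eq_harm}
\p_\mu\bigl(|\tilde g_j|^{1/2}\tilde g_j^{\mu\lambda}\bigr)=0,\qquad \Box_{\tilde g_j}=-\tilde g_j^{\mu\lambda}\p_\mu\p_\lambda .
\end{equation}
Let $q_j$ be the positive multiple of $\tilde g_j^{-1}$ with $q_j(d\tau,d\tau)=-1$. For each $\gamma$ in Step 3, the functions $(a_j/X_j)(s-\varphi_j)$ form a pair of waves. Indeed, (i) follows from Section \ref{sec_geom} and Lemma \ref{lem_wave}, (ii) from \eqref{eq_conf} and \eqref{eq_harm}, and (iii) from \eqref{eq_phi} and \eqref{eq_Uequal}.

Moreover, $d\varphi_2(0)=d\varphi_1(0)$ is a negative multiple of $\dot\gamma(0)^\flat$, so these covectors fill an open set of null directions. Proposition \ref{prop_local} gives $q_1=q_2$ near the origin.

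\smallskip
\emph{Step 5. The conformal factor.} We now have $\tilde g_2=\kappa\tilde g_1$ for some smooth $\kappa>0$. Then \eqref{eq_harm} gives $d(\kappa^{(n-1)/2})=0$. Since $n\geq2$ and $\kappa=1$ for $\tau<0$, we get $\tilde g_1=\tilde g_2$. Hence
\[
g_2=\zeta^{4/(n-1)}g_1,\qquad\zeta=X_1/X_2 .
\]
Apply \eqref{eq_conf} with $w=1/X_2$, first for $j=2$ and then for $j=1$. This gives $\Box_{\tilde g_1}w=m^2X_2^{-k}$ and $P_1\zeta=m^2\zeta^k$. Thus $\Box_{g_1}(\zeta-1)=m^2(\zeta^k-\zeta)$, and the right hand side is a smooth multiple of $\zeta-1$. Since $\zeta=1$ for $\tau<0$, local uniqueness for the Cauchy problem yields $\zeta=1$ near the origin. This proves \eqref{eq_goal} and the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cauchy}]
After a translation we may assume that $Q\subset\{t>0\}$. By (G2), an inextendible timelike curve stays outside $Q$ near both of its ends, so $t\to\pm\infty$ along it. It crosses each negative level of $t$ exactly once. Hence \eqref{a1} holds with $N=\R^n$ for both metrics.

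Let $u_1$ solve $\Box_{g_1}u_1=0$. Replace $u_1|_Q$ by a solution for $g_2$ with the same Cauchy data on $\p Q$. The resulting function is in $H^2_{\mathrm{loc}}$, solves $\Box_{g_2}u=0$ and equals $u_1$ for $t<0$. It is therefore the matching solution. Thus matching solutions agree outside $Q$.

Apply Theorem \ref{thm_det} with $m=0$, $\psi=\id$ and a cylinder $V_1=V_2=\R\times B$ disjoint from $Q$. Then $I^-(V_j)=\R^{1+n}$, so $\Phi$ is a global isometry. On the connected set $\R^{1+n}\setminus Q$, both $\Phi$ and $\id$ are local isometries from $g_1$ to $g_2$, and they agree for $t<0$. Hence they coincide there.
\end{proof}

\section{Vacuum correlations}\label{sec_vacuum}

We use the following result of Helin, Lassas, Oksanen and Saksala \cite[Theorem 2 and Section 5]{HLOS18}. Let $(N_j,h_j)$ be complete connected Riemannian manifolds of dimension at least two. Let $\psi_0:B_1\to B_2$ be an isometry between nonempty connected open subsets. Suppose that $\psi_0$ intertwines the maps $f\mapsto u|_{(0,\infty)\times B_j}$, where $f\in C_c^\infty((0,\infty)\times B_j)$ and $u$ solves $(\p_t^2-\Delta_{h_j})u=f$ with zero initial data. Then there is an isometry $N_1\to N_2$. It is constructed by matching the distance functions to a ball in $B_j$, and therefore it extends $\psi_0$.

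\begin{proof}[Proof of Theorem \ref{thm_vacuum}]
If $f$ is supported in $M^-$, then $Ef(t)=\int\omega^{-1}\sin((t-r)\omega)f(r)\,dr$ for $t<0$. Hence
\begin{equation}\label{eq_K}
Kf=i(2\omega)^{-1/2}\int e^{ir\omega}f(r)\,dr .
\end{equation}

\emph{Step 1. The early geometry.} Identify $B_1$ and $B_2$ with a single set $B$ by $\psi_0$, and let $\phi,\phi'\in C_c^\infty(B)$. Let $\Pi_j$ be the spectral measure of $\omega_j$, and put
\[
F_j(s)=\tfrac12\bigl\langle\omega_j^{-1/2}\phi,\,e^{is\omega_j}\omega_j^{-1/2}\phi'\bigr\rangle
=\int_0^\infty\frac{e^{is\lambda}}{2\lambda}\,d\langle\phi,\Pi_j(\lambda)\phi'\rangle .
\]
The measures $d\langle\phi,\Pi_j\phi'\rangle$ are real and have no atom at $0$. By \eqref{eq_K}, applying $W_j$ to $\beta(t)\phi$ and $\beta'(t)\phi'$, where $\beta,\beta'\in C_c^\infty(I)$, gives $\iint\beta(t)\beta'(r)F_j(r-t)\,dt\,dr$.

In case (a) we obtain $F_1=F_2$ near $s=0$. Both functions are continuous in $\{\im s\geq0\}$ and holomorphic in its interior, so $F_1=F_2$ everywhere. In case (b) we obtain $\re F_1=\re F_2$ on $\R$. In either case, uniqueness for the cosine transform shows that
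\[
\langle\phi,\Pi_1\phi'\rangle=\langle\phi,\Pi_2\phi'\rangle .
\]
Since $-\Delta_{h_j}=\omega_j^2-m^2$, the operators $(-\Delta_{h_j})^{-1/2}\sin\bigl(t(-\Delta_{h_j})^{1/2}\bigr)$ have the same kernel on $B\times B$ for all $t$. By Duhamel's formula the hypothesis of the result above holds, and $\psi_0$ extends to an isometry $N_1\to N_2$. We may thus assume that $M_1^-=M_2^-=M^-$ and $\psi_0=\id$.

\smallskip
\emph{Step 2. The incoming waves.} Fix $f\in C_c^\infty(V_1)$, and let
\[
\eta=K_1f-K_2\psi_*f\in L^2(N).
\]
For $\phi\in C_c^\infty(B)$ consider
\[
F(s)=\langle\eta,\,e^{is\omega}\omega^{-1/2}\phi\rangle=\int_m^\infty e^{is\lambda}\,d\mu(\lambda),
\]
where $\mu$ is a finite complex measure. We claim that $F=0$ in $\{\im s\geq0\}$.

In case (a), the hypothesis and \eqref{eq_K} give $F=0$ on $I$. The claim follows since $F$ is holomorphic in the upper half-plane.

In case (b) they give $\im F=0$ on the half-line $I$. The function $2i\im F$ is the Fourier transform of the measure $\mu-\check\mu$, where $\check\mu$ is the complex conjugate of $\mu$ reflected about $0$. Since its Fourier transform vanishes on a half-line, this measure is the boundary value of a function holomorphic in a half-plane. It vanishes on $(-m,m)$, so it is zero. The measures $\mu$ and $\check\mu$ have disjoint supports, and therefore $\mu=0$. This proves the claim.

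Differentiating $F(ir)=0$ in $r>0$, we see that the function
\[
v(r)=\omega^{1/2}e^{-r\omega}\eta
\]
vanishes in $(0,\infty)\times B$. It solves the elliptic equation $(\p_r^2+\Delta_h-m^2)v=0$ in the connected manifold $(0,\infty)\times N$. By unique continuation \cite[Theorem 17.2.6]{Hor} we get $v=0$, and thus $\eta=0$.

The operator $\omega$ is real and injective, so the real and imaginary parts of $e^{-it\omega}Kf$ determine the Cauchy data of $Ef$ at any time $t<0$. Hence $\eta=0$ means that $E_1f=E_2\psi_*f$ in $M^-$. This is condition \eqref{eq_data}, and Theorem \ref{thm_det} completes the proof.
\end{proof}

\end{document}
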